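\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\LO}{\mathrm{LO}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\dn}[1]{\langle #1\rangle}

\title[Countably categorical graphs of large girth]{Countably categorical graphs of large girth and infinite chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hrushovski's amalgamation method produces $\omega$-categorical graphs of large girth in which all degrees are infinite. These graphs are sparse, hence finitely colorable, and Evans, Hubi\v cka and Ne\v set\v ril used their sparsity to show that they have no $\omega$-categorical Ramsey expansion. We prove that sparsity can be avoided. For every $g$, there is an $\omega$-categorical graph of girth greater than $g$ and infinite chromatic number. It satisfies the Ramsey theorem for colorings of vertices and of edges, and its flow of linear orderings is minimal and uniquely ergodic.
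\end{abstract}

\maketitle

\section{Introduction}

In 1959, Erd\H os \cite{Er} proved that the girth and the chromatic number of a finite graph can be simultaneously as large as desired. A disjoint union of such graphs has large girth and infinite chromatic number, but has no reason to be symmetric. This paper settles the problem of whether both properties can be achieved by an \emph{$\omega$-categorical} graph, that is, by a countable graph whose automorphism group has finitely many orbits on $n$-tuples for every $n$.

There is no difficulty when only short odd cycles are excluded. Henson's graph \cite{He} is $\omega$-categorical, is triangle-free, and contains every finite triangle-free graph, and Cherlin, Shelah and Shi \cite{CSS} obtained analogous graphs for any odd girth. The situation changes with the cycle of length four. If it is absent, two vertices have at most one common neighbor, and $\omega$-categoricity requires that the process of adding common neighbors to a set of $n$ vertices stop after a number of steps bounded in terms of $n$. It is already difficult to reconcile this with the requirement that all degrees be infinite. That was done by Hrushovski \cite{Hr} with his construction of an $\omega$-categorical pseudoplane; see \cite{Ev} and \cite[Section 4]{EHN} for the version relevant here.

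Hrushovski's method rests on a \emph{predimension}, a weighted difference between the number of vertices and the number of edges, which has to be nonnegative on every finite subgraph. The resulting graphs are therefore \emph{sparse}: their finite subgraphs have bounded average degree. In particular, they have finite chromatic number. To our knowledge, all published $\omega$-categorical graphs without four-cycles are sparse.

Sparsity also has dynamical consequences. A \emph{flow} of a topological group is a continuous action on a nonempty compact Hausdorff space, and the group is \emph{extremely amenable} if each of its flows has a fixed point. For automorphism groups, Kechris, Pestov and Todorcevic \cite{KPT} showed that extreme amenability amounts to a structural Ramsey theorem. The next result thus provided the first $\omega$-categorical structure with no $\omega$-categorical Ramsey expansion.

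\begin{thm}[Evans--Hubi\v cka--Ne\v set\v ril, \cite{EHN}, Theorem 3.7]\label{thm:EHN}
Let $\Gamma$ be a countable sparse graph in which all degrees are infinite. Then every extremely amenable subgroup of $\Aut(\Gamma)$ has infinitely many orbits on pairs of vertices.
\end{thm}

This raises the question of whether sparsity, and the failure of Ramsey's theorem that comes with it, is a defect of the method or an unavoidable feature of $\omega$-categorical graphs without four-cycles. We have not found the question stated in print. Our main result answers it.

\begin{thm}\label{thm:main}
For every $g\geq 4$, there is an $\omega$-categorical graph $\Gamma$ such that:
\begin{enumerate}
\item[i)] The girth of $\Gamma$ is greater than $g$, and $\Aut(\Gamma)$ is transitive on vertices and on edges.
\item[ii)] For every finite $F\subset\Gamma$ and every finite coloring of the vertices of $\Gamma$, there is $\gamma\in\Aut(\Gamma)$ such that $\gamma(F)$ is monochromatic.
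\item[iii)] For every finite $F\subset\Gamma$ and every finite coloring of the edges of $\Gamma$, there is $\gamma\in\Aut(\Gamma)$ such that all edges inside $\gamma(F)$ have the same color.
\end{enumerate}
In particular, $\Gamma$ has infinite chromatic number.
\end{thm}

Graphs of uncountable chromatic number contain four-cycles \cite{EH}, so every model of the theory of $\Gamma$ has chromatic number exactly $\aleph_0$. The same construction shows that $\omega$-categoricity is compatible with quite arbitrary finite subgraphs of large girth.

\begin{thm}\label{thm:prescribed}
Let $(H_i)_{i\in\N}$ be finite graphs whose girths tend to infinity. The graph $\Gamma$ of Theorem \ref{thm:main} can be chosen to contain $H_i$ as an induced subgraph for infinitely many $i$.
\end{thm}

Our last result concerns the flow $\LO(\Gamma)$ of all linear orderings of the vertices. A flow is \emph{minimal} if all its orbits are dense, and \emph{uniquely ergodic} if it carries exactly one invariant Borel probability measure. We write $[q]=\{0,\ldots,q-1\}$.

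\begin{thm}\label{thm:orders}
The graph $\Gamma$ can moreover be chosen so that:
\begin{enumerate}
\item[i)] For every $q$, every $\Aut(\Gamma)$-invariant Borel probability measure on $\LO(\Gamma)\times[q]^{\Gamma}$ is invariant under all permutations of the vertices.
\item[ii)] The flow $\Aut(\Gamma)\curvearrowright\LO(\Gamma)$ is minimal and uniquely ergodic.
\end{enumerate}
\end{thm}

Jahel and Tsankov \cite{JT} proved a de Finetti theorem, and a unique ergodicity theorem for linear orderings, for transitive $\omega$-categorical structures with weak elimination of imaginaries and no algebraicity. The graph $\Gamma$ falls outside their hypotheses, since a vertex is determined by any two of its neighbors.

Let us describe the proof. We keep Hrushovski's predimension, his closed embeddings and his exponential control on the size of closed sets. The new ingredient is the following. Whenever a dense but locally tree-like configuration is needed, we place a new element above it, with a weight large enough to cancel its deficit, much as one truncates a matroid. This is done infinitely many times, and later configurations contain earlier ones. The predimension is then no longer submodular for the usual reasons. Most of the work consists in recovering submodularity, by showing that the configurations can be removed one at a time along small boundaries. The configurations themselves come from known finite results: those of Erd\H os and Hajnal \cite{EH}, the girth Ramsey theorem of Reiher and R\"odl \cite{RR}, and a probabilistic argument of Ne\v set\v ril and R\"odl \cite{NR} and of Angel, Kechris and Lyons \cite{AKL}.

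Section \ref{s:complexes} introduces the class of finite structures. Its properties are established in Sections \ref{s:block}, \ref{s:amalg} and \ref{s:submod}. Theorems \ref{thm:main}, \ref{thm:prescribed} and \ref{thm:orders} are proved in Section \ref{s:limit}. We do not prove that $\Gamma$ has an $\omega$-categorical Ramsey expansion; this point is discussed in Section \ref{s:scope}.

\section{Complexes and blocks}\label{s:complexes}

Fix $g\geq4$. We will choose by induction finite posets $Q_0,Q_1,\ldots$, called \emph{blocks}, whose elements carry labels in $\N$. The block $Q_k$ has a greatest element, labeled $k$, and its other elements have smaller labels. It comes with an integer weight $w_k$ and two thresholds $\ell_k\leq L_k$. The block $Q_0$ is a single point, with $w_0=g$ and $\ell_0=L_0=0$.

A \emph{complex} is a finite labeled poset in which, for every element $c$, the set
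$$\dn c=\{x : x\preceq c\}$$
is isomorphic to $Q_k$, where $k$ is the label of $c$. The elements are called \emph{cells}, and those of label $0$ are called \emph{vertices}. Any constant attached to the label of $c$ is also indexed by $c$, as in $w_c,\ell_c,L_c$. A \emph{$k$-complex} is a complex whose labels are at most $k$, and a \emph{subcomplex} is a downward closed subset. For an arbitrary set $X$ of cells and a cell $c$, put
$$\delta(X)=\sum_{x\in X}w_x,\qquad \rho_c=\delta(\dn c).$$

\begin{defn}
Let $A$ be a subcomplex of a complex $B$. It is \emph{saturated} in $B$ if $|A\cap\dn c|\leq L_c$ for every $c\in B\smallsetminus A$. It is \emph{closed} in $B$, written $A\leq B$, if it is saturated and
$$\delta(Y\smallsetminus A)\geq1\quad\text{for every saturated subcomplex $Y$ of $B$ with } Y\not\subset A.$$
\end{defn}

The following facts are immediate, and will be used without comment.
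\begin{enumerate}
\item[i)] If $Y$ is saturated in $B$ and $A$ is a subcomplex of $B$, then $Y\cap A$ is saturated in $A$. If $Y$ is saturated in $A$ and $A$ is saturated in $B$, then $Y$ is saturated in $B$.
\item[ii)] Every subcomplex $X$ lies in a least saturated subcomplex $\sat_B(X)$. It is reached by repeatedly adding $\dn c$ whenever $c$ is missing and more than $L_c$ elements of $\dn c$ are present.
\item[iii)] The relation $\leq$ is transitive. If $A\leq B$ and $X$ is saturated in $B$, then $A\cap X\leq X$.
\end{enumerate}

When $c$ is a maximal cell of a complex $Y$, its \emph{boundary} in $Y$ is
$$\partial_Yc=\dn c\cap\bigcup\{\dn{c'}: c'\neq c\text{ is maximal in }Y\}.$$

\begin{defn}
The class $\K$ consists of the complexes $B$ such that:
\begin{enumerate}
\item[(K1)] Every saturated subcomplex $Y$ has fewer than $2^{\delta(Y)}$ maximal cells.
\item[(K2)] $\dn c\leq B$ for every cell $c$.
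\item[(K3)] Every nonempty saturated subcomplex $Y$ has a maximal cell $c$ with $|\partial_Yc|\leq\ell_c$.
\end{enumerate}
The class of $k$-complexes in $\K$ is denoted $\K_k$.
\end{defn}

By (K1), nonempty saturated subcomplexes have $\delta\geq1$, so $\emptyset\leq B$. A saturated subcomplex of a member of $\K_k$ is again in $\K_k$. Note also that $\K_k$ depends only on $Q_0,\ldots,Q_k$ and their constants, and that $Q_0\in\K_0$.

We now explain which blocks are allowed. A sequence $S_1,\ldots,S_t$ of subcomplexes of a complex is a \emph{forest} if, for each $i>1$, the set $S_i\cap(S_1\cup\dots\cup S_{i-1})$ is closed both in $S_i$ and in $S_1\cup\dots\cup S_{i-1}$.

\begin{defn}
An \emph{$n$-local system of copies of $B$} is a complex $C$ together with a nonempty family $\Sy$ of subcomplexes, each isomorphic to $B$, such that $C=\bigcup\Sy$ and any $n$ or fewer members of $\Sy$ occur together in a forest of members of $\Sy$.
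\end{defn}

Suppose that $k\geq 1$ and that $Q_0,\ldots,Q_{k-1}$ have been chosen. Choose a nonempty $B\in\K_{k-1}$ and put
$$b=|B|,\qquad d=\delta(B),\qquad \rho=d+k,\qquad \beta=bd,\qquad s=b\rho,$$
$$\ell=(2\beta)^{2\rho}s,\qquad L=2\beta\ell,\qquad m=3\beta L,\qquad n=m+b.$$
Then choose an $n$-local system $(C,\Sy)$ of copies of $B$. The block $Q_k$ is $C$ with a greatest element added. Its constants are
$$w_k=\rho-\delta(C),\qquad \ell_k=\ell,\qquad L_k=L.$$
Thus $\delta(Q_k)=\rho$, however negative $\delta(C)$ may be. Since $B$ contains a vertex, (K2) gives $d\geq g$, and so $L\geq 2g$.

\begin{thm}\label{thm:class}
For any choice of blocks as above, the following hold for every $k$.
\begin{enumerate}
\item[$(\mathrm A_k)$] Suppose that a complex $D$ is the union of subcomplexes $B_1,B_2\in\K_k$, and that $B_1\cap B_2$ is closed in both. Then $D\in\K_k$ and $B_1,B_2\leq D$.
\item[$(\mathrm B_k)$] Let $A\leq B\in\K_k$, and let $X,U,V$ be saturated in $B$ with $(U\cup V)\cap A\subset X\subset A$. Then $X\cup U\cup V$ is contained in a saturated $W$ with $\delta(W)\leq\delta(X\cup U\cup V)$.
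\end{enumerate}
\end{thm}

The case $A=X=\emptyset$ of $(\mathrm B_k)$ is the submodularity we are after, and the general case is what makes the induction work. Here is its main consequence.

\begin{prop}\label{p:closure}
Assume $(\mathrm B_k)$. Let $B\in\K_k$ and $X\subset B$. Among the saturated subcomplexes containing $X$, let $P$ minimize $\delta$ and, subject to this, be maximal. Then $P\leq B$ and $\delta(P)\leq\sum_{c\in X}\rho_c$.
\end{prop}

\begin{proof}
Let $Y\not\subset P$ be saturated. There is a saturated $W\supset P\cup Y$ with $\delta(W)\leq\delta(P)+\delta(Y\smallsetminus P)$. By the choice of $P$ we have $\delta(W)>\delta(P)$, so $\delta(Y\smallsetminus P)\geq1$.

If $U$ and $V$ are saturated, then $\delta(U\cap V)\geq0$, so $U\cup V$ lies in a saturated $W$ with $\delta(W)\leq\delta(U)+\delta(V)$. Applying this repeatedly to the sets $\dn c$, $c\in X$, gives the bound.
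\end{proof}

Theorem \ref{thm:class} is proved by induction on $k$ in the next three sections.

\section{The local structure of a block}\label{s:block}

Throughout this section, $k\geq1$, we assume $(\mathrm A_{k-1})$ and $(\mathrm B_{k-1})$, and we keep the notation used to define $Q_k$. By (K2) for $B$, every cell $c$ of $C$ satisfies $\rho_c\leq d$.

\begin{prop}\label{p:forest}
Let $T$ be the union of a forest $S_1,\ldots,S_t$ of members of $\Sy$. Then $T\in\K_{k-1}$, each $S_i$ is closed in $T$, and $|Y|\leq b\,\delta(Y)$ for every saturated $Y\subset T$. Moreover, $|\sat_T(X)|\leq\beta|X|$ for every subcomplex $X$ of $T$.
\end{prop}

\begin{proof}
The first two assertions follow from $(\mathrm A_{k-1})$. The set $Y$ is the disjoint union of the sets $(Y\cap S_i)\smallsetminus(S_1\cup\dots\cup S_{i-1})$. Each of them has at most $b$ elements, and has $\delta\geq1$ unless it is empty. This gives the third assertion. The last one follows from it and from Proposition \ref{p:closure}.
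\end{proof}

Call a subcomplex of $C$ \emph{small} if it is saturated in $C$ and has at most $m$ elements. A saturated subcomplex of $Q_k$ other than $Q_k$ itself has at most $L$ elements, so it is small. Call $P$ \emph{locally closed} if it is small and $P\leq W$ for every small $W\supset P$.

\begin{prop}\label{p:small}
\
\begin{enumerate}
\item[i)] Every small $W$ belongs to $\K_{k-1}$ and satisfies $|W|\leq b\,\delta(W)$. In particular, $\emptyset$ is locally closed.
\item[ii)] Let $X$ be a subcomplex of $C$ with $|X|\leq3L$. Then $\sat_C(X)$ is small, and $X$ is contained in a locally closed $P$ with $|P|\leq\beta|X|$.
\end{enumerate}
\end{prop}

\begin{proof}
Any set of at most $n$ cells of $C$ lies in the union $T$ of a forest. So i) follows from Proposition \ref{p:forest}.

For ii), run the process leading from $X$ to $\sat_C(X)$. Each step adds at most $b$ cells. If the size ever exceeded $\beta|X|$, the first subcomplex for which this happens would have at most $n$ cells, and would lie in the union $T$ of a forest. It would then lie in $\sat_T(X)$, contradicting Proposition \ref{p:forest}. Hence $\sat_C(X)$ is small.

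Among the small subcomplexes containing $X$, let $P$ minimize $\delta$ and, subject to this, be maximal. Saturated subcomplexes of a small subcomplex are small. Therefore Proposition \ref{p:closure}, applied inside each small $W\supset P$, shows that $P$ is locally closed. Applied inside $\sat_C(X)$, it shows that $\delta(P)\leq d|X|$. By i), $|P|\leq\beta|X|$.
\end{proof}

\begin{prop}\label{p:blocksub}
Let $P$ be locally closed with $|P|\leq L$. Let $X,U,V$ be saturated in $Q_k$, with $(U\cup V)\cap P\subset X\subset P$. Then $X\cup U\cup V$ is contained in a saturated subcomplex $W$ of $Q_k$ with $\delta(W)\leq\delta(X\cup U\cup V)$.
\end{prop}

\begin{proof}
We may assume that $U,V\neq Q_k$. Then $W_0=\sat_C(P\cup U\cup V)$ is small and $P\leq W_0$. By $(\mathrm B_{k-1})$ in $W_0$, there is a small $W_1\supset X\cup U\cup V$ with $\delta(W_1)\leq\delta(X\cup U\cup V)$. If $|W_1|\leq L$, it is saturated in $Q_k$ and we take $W=W_1$. Otherwise
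$$\delta(W_1)>L/b\geq\rho=\delta(Q_k),$$
and we take $W=Q_k$.
\end{proof}

\begin{prop}\label{p:blockinK}
Every $S\in\Sy$ is closed in $Q_k$, and $Q_k\in\K_k$.
\end{prop}

\begin{proof}
Any set of at most $L$ cells of $C$ lies in the union $T$ of a forest having $S$ as a member, and then $S\leq T$. Applied to a single cell, this shows that $S$ is saturated in $C$, hence in $Q_k$ because $b\leq L$. Applied to a saturated $Y\neq Q_k$ with $Y\not\subset S$, it gives $\delta(Y\smallsetminus S)\geq1$. Finally, $\delta(Q_k\smallsetminus S)=\rho-d\geq1$. So $S\leq Q_k$.

Condition (K2) for $Q_k$ follows by transitivity. Conditions (K1) and (K3) are clear for $Y=Q_k$, and hold for the other saturated subcomplexes because these are small.
\end{proof}

\section{Amalgamation}\label{s:amalg}

In this section and the next one, $k\geq0$ and we assume $(\mathrm A_j)$ and $(\mathrm B_j)$ for all $j<k$. The results of Section \ref{s:block} then apply to $\dn c$ whenever $c$ is a cell of a $k$-complex and is not a vertex. For a vertex $c$, we put $s_c=0$ and declare $\emptyset$ to be locally closed in $\dn c$; Proposition \ref{p:blocksub} then holds trivially. In all cases $s_c\leq\ell_c$. We begin with three facts about boundaries.

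\begin{prop}\label{p:trace}
Let $B$ be a $k$-complex satisfying \textup{(K2)}, let $A\leq B$, and let $c\in B\smallsetminus A$. Then $|A\cap\dn c|\leq s_c$.
\end{prop}

\begin{proof}
We may assume that $c$ is not a vertex. The set $A\cap\dn c$ is saturated in $\dn c$ and omits $c$, so it is small. Since $\dn c$ is saturated in $B$, we have $\delta(A\cap\dn c)<\rho_c$. Now use Proposition \ref{p:small} i).
\end{proof}

\begin{prop}\label{p:peel}
Let $c$ be a maximal cell of a $k$-complex $Y$. Let $O$ be a subcomplex with $\partial_Yc\subset O\subset\dn c\smallsetminus\{c\}$ and $|O|\leq2\ell_c$. Then there is $P\supset O$, locally closed in $\dn c$, such that $|P|\leq L_c$ and
$$Y'=(Y\smallsetminus\dn c)\cup P$$
is a saturated subcomplex of $Y$.
\end{prop}

\begin{proof}
Take $P$ from Proposition \ref{p:small} ii), or $P=\emptyset$ if $c$ is a vertex. Then $|P|\leq L_c$, so $P$ is saturated in $\dn c$. The set $Y'$ is downward closed because $P\supset\partial_Yc$. If $x\in Y\smallsetminus Y'$, then $x\in\dn c\smallsetminus P$ and $Y'\cap\dn x=P\cap\dn x$, which has at most $L_x$ elements.
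\end{proof}

\begin{prop}\label{p:relative}
Let $A\leq B\in\K_k$ with $A\neq B$. Then $B$ has a maximal cell $c\notin A$ such that
$$|\partial_Bc\cup(A\cap\dn c)|\leq2\ell_c.$$
\end{prop}

\begin{proof}
Let $Y$ be the least saturated subcomplex containing $B\smallsetminus A$. By (K3), it has a maximal cell $c$ with $|\partial_Yc|\leq\ell_c$. If $c$ were in $A$, Proposition \ref{p:peel} would give a smaller saturated subcomplex containing $B\smallsetminus A$. So $c\notin A$. Any cell of $B$ above $c$ is then outside $A$, hence in $Y$, and so $c$ is maximal in $B$. Every other maximal cell of $B$ is in $A$ or is maximal in $Y$. Therefore $\partial_Bc\subset\partial_Yc\cup(A\cap\dn c)$, and Proposition \ref{p:trace} finishes the proof.
\end{proof}

Amalgamation will only give (K3) with $2\ell_c$ in place of $\ell_c$. The next proposition, which is the heart of the paper, shows that the lost factor is recovered automatically.

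\begin{prop}\label{p:core}
Let $D$ be a $k$-complex satisfying \textup{(K1)} and \textup{(K2)}. Assume that every nonempty saturated $Y\subset D$ has a maximal cell $c$ with $|\partial_Yc|\leq2\ell_c$. Then $D$ satisfies \textup{(K3)}.
\end{prop}

\begin{proof}
Suppose that $Y$ is nonempty and saturated, and that $|\partial_Yc|>\ell_c$ for each of its maximal cells $c$. We will show that $\delta(Y)\leq0$, which contradicts (K1).

Starting from $Y$, repeatedly choose a maximal cell $c$ whose boundary has at most $2\ell_c$ elements, and pass to the least saturated subcomplex containing the other maximal cells. By Proposition \ref{p:peel}, this subcomplex omits $c$. Numbering the steps backwards, we obtain saturated subcomplexes
$$\emptyset=Y_0\subset Y_1\subset\dots\subset Y_t=Y,\qquad Y_i=Y_{i-1}\cup\dn{c_i},\qquad c_i\notin Y_{i-1},$$
where $Y_{i-1}$ is the least saturated subcomplex containing the maximal cells of $Y_i$ other than $c_i$. Put $E_i=Y_{i-1}\cap\dn{c_i}$. This set is saturated, so $\delta(E_i)\geq0$, and
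\begin{equation}\label{e:sum}
\delta(Y)=\sum_{i=1}^t\rho_{c_i}-\sum_{i=1}^t\delta(E_i).
\end{equation}

\emph{Step 1: each $c_i$ has a large boundary at some stage.} Let $\tau(i)$ be the largest $j$ such that $c_i$ is a maximal cell of $Y_j$. We claim that
\begin{equation}\label{e:large}
|\partial_{Y_{\tau(i)}}c_i|>\ell_{c_i}.
\end{equation}
If $\tau(i)=t$, this is our assumption. Otherwise, put $j=\tau(i)$. The maximal cells of $Y_{j+1}$ other than $c_{j+1}$ are maximal in $Y_j$ and differ from $c_i$. If \eqref{e:large} failed, Proposition \ref{p:peel} would give a saturated subcomplex smaller than $Y_j$ containing all of them, contrary to the definition of $Y_j$. In particular, no $c_i$ is a vertex.

\emph{Step 2: counting how often $\dn{c_i}$ is met by later cells.} Call $i$ \emph{rich} if $\delta(E_i)\geq2\rho_{c_i}$, and \emph{poor} otherwise. For every $i$, we define subcomplexes
$$E_i\subset P_i^{i+1}\subset P_i^{i+2}\subset\dots\subset P_i^{t+1}\subset\dn{c_i}$$
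such that $F_{ij}:=\dn{c_i}\cap\dn{c_j}$ is contained in $P_i^{j+1}$ for all $j>i$. We say that $j$ \emph{hits} $i$ if $j>i$ and $F_{ij}\not\subset P_i^j$.

If $i$ is rich, all the $P_i^j$ are equal to $\dn{c_i}$, and $i$ is never hit. Let $i$ be poor, and drop the index $c_i$ from the constants. The set $E_i$ is small in $\dn{c_i}$, so $|E_i|\leq2s$. Let $P_i^{i+1}\supset E_i$ be locally closed with at most $2\beta s$ elements. If $j$ does not hit $i$, put $P_i^{j+1}=P_i^j$. If $j$ is the $2\rho$-th index to hit $i$, put $P_i^{j+1}=\dn{c_i}$. If it is the $h$-th with $h<2\rho$, let $P_i^{j+1}$ be a locally closed set containing $P_i^j\cup F_{ij}$, with at most $(2\beta)^{h+1}s$ elements.

This last choice is possible as long as $j\leq\tau(i)$. Indeed, in that case $c_i\notin\dn{c_j}$, so $|F_{ij}|\leq s$ by Proposition \ref{p:trace}, and Proposition \ref{p:small} ii) applies because
$$\beta\big((2\beta)^hs+s\big)\leq(2\beta)^{h+1}s\leq\ell.$$
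If $i$ were hit by fewer than $2\rho$ indices $j\leq\tau(i)$, then $P_i^{\tau(i)+1}$ would have at most $\ell$ elements. But this set contains $\partial_{Y_{\tau(i)}}c_i$, since the maximal cells of $Y_j$ are among $c_1,\ldots,c_j$. This contradicts \eqref{e:large}. So the construction reaches $\dn{c_i}$ in time, and \emph{every poor $i$ is hit exactly $2\rho_{c_i}$ times}.

When $j$ hits $i$, the set $P_i^j$ is locally closed in $\dn{c_i}$, the set $F_{ij}$ is small, and their union lies in a small subcomplex by Proposition \ref{p:small} ii). Therefore
\begin{equation}\label{e:hit}
\delta(F_{ij}\smallsetminus P_i^j)\geq1.
\end{equation}

\emph{Step 3: $\delta(E_j)$ is at least the number of indices hit by $j$.} Fix $j$ and put $Z=\bigcup_{i<j}P_i^j\subset Y_{j-1}$. For distinct $i,i'<j$ we have $\dn{c_i}\cap\dn{c_{i'}}\subset P_i^j$. Hence $Z\cap\dn{c_i}=P_i^j$, and $Y_{j-1}\smallsetminus Z$ is the disjoint union of the sets $\dn{c_i}\smallsetminus P_i^j$. Each $P_i^j$ is saturated in $\dn{c_i}$, so $Z$ is saturated in $Y_{j-1}$, and thus in $D$. It follows that
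$$\delta(E_j)=\delta(Z\cap\dn{c_j})+\sum_{i<j}\delta(F_{ij}\smallsetminus P_i^j),$$
where the first term is nonnegative by (K1). The claim now follows from \eqref{e:hit}.

By Steps 2 and 3, the sum $\sum_j\delta(E_j)$ is at least the sum of $2\rho_{c_i}$ over the poor indices. By definition, it is also at least the sum of $2\rho_{c_i}$ over the rich ones. Averaging these two bounds and using \eqref{e:sum}, we get $\delta(Y)\leq0$.
\end{proof}

\begin{proof}[Proof of $(\mathrm A_k)$]
Put $A=B_1\cap B_2$. For $c\in B_2\smallsetminus A$ we have $B_1\cap\dn c=A\cap\dn c$, so $B_1$ is saturated in $D$. Let $Y$ be saturated in $D$, and put $Y_i=Y\cap B_i$. Then $Y\smallsetminus B_1=Y_2\smallsetminus A$, which shows that $B_1\leq D$. Likewise $B_2\leq D$, and (K2) follows by transitivity.

If $Y$ lies in $B_1$ or in $B_2$, it satisfies the requirements of (K1) and (K3). Assume that it does not. Then $\delta(Y)\geq\delta(Y_i)+1$ for $i=1,2$, and the number of maximal cells of $Y$ is less than
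$$2^{\delta(Y_1)}+2^{\delta(Y_2)}\leq2^{\delta(Y)}.$$
This proves (K1). Next, apply Proposition \ref{p:relative} to $Y\cap A\leq Y_2$. The resulting cell $c$ is maximal in $Y$, and $\partial_Yc\subset\partial_{Y_2}c\cup(A\cap\dn c)$ has at most $2\ell_c$ elements. Proposition \ref{p:core} now gives (K3).
\end{proof}

\section{Submodularity}\label{s:submod}

To complete the proof of Theorem \ref{thm:class}, it remains to establish $(\mathrm B_k)$.

\begin{proof}[Proof of $(\mathrm B_k)$]
We argue by induction on $|B|$. If $A=B$, take $W=X$. Otherwise, Propositions \ref{p:relative} and \ref{p:peel} provide a maximal cell $c$ and a saturated $B'\supset A$ such that
$$B=B'\cup\dn c,\qquad c\notin B',$$
and such that $P=B'\cap\dn c$ is locally closed in $\dn c$ with $|P|\leq L_c$. Note that $A\leq B'\in\K_k$.

We enlarge $R=X\cup U\cup V$ in several steps. At each step, the trace of $R$ on $B'$, or its trace on $\dn c$, is replaced by a subcomplex of the same side which contains it and has no larger predimension. Since $\delta$ is additive, such a step does not increase $\delta(R)$.

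The trace of $R$ on $B'$ is $X\cup(U\cap B')\cup(V\cap B')$. By the induction hypothesis, it can be replaced by a saturated $W_1\subset B'$. The trace on $\dn c$ is then
$$(W_1\cap P)\cup(U\cap\dn c)\cup(V\cap\dn c),$$
and $(U\cup V)\cap P\subset W_1\cap P$. By Proposition \ref{p:blocksub}, it can be replaced by a saturated $W_2\subset\dn c$.

Now $R=W_1\cup W_2$, where $W_1\subset B'$ and $W_2\subset\dn c$ are both saturated in $B$. Each of the two traces of such a set is a union of two saturated subcomplexes. If one of them is not saturated, replace it by a saturated one, using the induction hypothesis with $A=\emptyset$, or Proposition \ref{p:blocksub} with $P=\emptyset$. The new set $R$ has the same form and is strictly larger. After finitely many steps, both traces are saturated. Since every $\dn x$ lies in $B'$ or in $\dn c$, the set $R$ is then saturated in $B$, and we take $W=R$.
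\end{proof}

\section{The generic graph}\label{s:limit}

We now choose the blocks and pass to the limit. For $k=1$, let $B$ be a single vertex and let $C$ consist of two vertices. Cells of label $1$ are called \emph{edges}. An edge $e$ has $\rho_e=g+1$ and $w_e=1-g$. The vertices and edges of a complex form its \emph{graph}.

\begin{prop}\label{p:girth}
The graph of any $B\in\K$ is simple and has girth greater than $g$. If $A\leq B$, the graph of $A$ is an induced subgraph of it.
\end{prop}

\begin{proof}
A cycle of length $q$, with $2\leq q\leq g$, is a subcomplex $Y$ with $2q$ cells. It is saturated because $L_k\geq2g$ for $k\geq1$. For a vertex $v$ of $Y$ we have $\delta(Y\smallsetminus\{v\})=q-g\leq0$, contradicting (K2). If an edge $e\notin A$ had both ends in $A$, we would have $\delta(\dn e\smallsetminus A)=1-g<0$, contradicting $A\leq B$.
\end{proof}

Following \cite{RR}, call a family of copies of a graph a \emph{forest of copies} if it can be enumerated so that each copy shares with the union of the previous ones either at most one vertex, or exactly the two ends of an edge belonging to both. We use two results from finite combinatorics. In a hypergraph of girth greater than $n$, any $n$ or fewer hyperedges can be enumerated so that each meets the union of the previous ones in at most one vertex.

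\begin{thm}[Erd\H os--Hajnal, \cite{EH}; see also \cite{NR}]\label{thm:EH}
Let $v,n\geq2$. There are $v$-uniform hypergraphs of girth greater than $n$ and arbitrarily large chromatic number. Moreover, for some $\eta>0$ and arbitrarily large $N$, there is a $v$-uniform hypergraph of girth greater than $n$ with $N$ vertices and at least $N^{1+\eta}$ hyperedges.
\end{thm}

\begin{thm}[Reiher--R\"odl, \cite{RR}, Theorem 1.7]\label{thm:RR}
For every finite graph $F$ and all $r,n\geq 1$, there are a finite graph $H$ and a family $\mathcal H$ of induced copies of $F$ in $H$ such that every $r$-coloring of the edges of $H$ is constant on some member of $\mathcal H$, and any $n$ or fewer members of $\mathcal H$ belong to a forest of copies contained in $\mathcal H$.
\end{thm}

Let $B\in\K_{k-1}$. Suppose that we are given a nonempty finite family of copies of its graph, any $n$ or fewer of which belong to a subfamily that is a forest of copies. Complete each of them to a copy of $B$, using new cells of label at least $2$ for each copy. The result is an $n$-local system. Indeed, the intersections arising in a forest of copies are empty or of the form $\dn c$. They are closed by (K1) and (K2), since the partial unions belong to $\K$ by $(\mathrm A_{k-1})$.

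In this way we obtain, for every $n$, systems of the following four kinds. In the first three, $B\in\K$ contains an edge, its vertex set $F$ has $v$ elements, and $r\geq1$.

\begin{enumerate}
\item[(V)] A system such that every $r$-coloring of the vertices is constant on some member. Place a copy of $B$ on each hyperedge of a hypergraph from Theorem \ref{thm:EH} with chromatic number greater than $r$.

\item[(E)] A system such that every $r$-coloring of the edges is constant on some member. Apply Theorem \ref{thm:RR} to the graph of $B$.

\item[(O)] A system obtained as follows. A \emph{pattern} on a set is a linear ordering of it together with a map to $[r]$. Take a hypergraph from Theorem \ref{thm:EH} with $N$ vertices and $E\geq N^{1+\eta}$ hyperedges, and place $B$ on each hyperedge $e$ by means of a bijection $\varphi_e:F\to e$. For a pattern $x$ on the hypergraph and a pattern $p$ on $F$, let $f(x,p)$ be the proportion of those $e$ for which $x$ pulls back to $p$ under $\varphi_e$. We require that
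\begin{equation}\label{e:pattern}
|f(x,p)-f(x,\sigma p)|\leq1/r
\end{equation}
for all $x$, all $p$ and all permutations $\sigma$ of $F$.

\item[(H)] The system of all edges of a nonempty graph $H_i$ of girth greater than $n$, with $B=Q_1$, after a pendant edge has been attached to each isolated vertex. The index $i$ can be taken as large as we wish. (Empty graphs $H_i$ need no attention.)
\end{enumerate}

The bijections in (O) exist by the argument of \cite{NR} and \cite{AKL}, which was also used to prove exchangeability in \cite{BJM}. Choose them independently and uniformly at random. For fixed $x,p,\sigma$, the difference in \eqref{e:pattern} is an average of $E$ independent centered variables with values in $[-1,1]$. By Hoeffding's inequality, \eqref{e:pattern} fails with probability at most $2\exp(-E/(2r^2))$. There are only $\exp(O(N\log N))$ triples $(x,p,\sigma)$, so a suitable choice exists when $N$ is large.

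Each $\K_k$ has countably many isomorphism types. By bookkeeping, we can therefore choose $Q_2,Q_3,\ldots$ so that, for every $B\in\K$ containing an edge and every $r$, each of (V), (E) and (O) is used for $(B,r)$ at some stage. Given a sequence $(H_i)$ as in Theorem \ref{thm:prescribed}, we also use (H) for infinitely many indices $i$.

By Theorem \ref{thm:class}, two members of $\K$ can be amalgamated over any common closed subcomplex, including the empty one, by taking their disjoint union over it. The usual Fra\"iss\'e construction therefore gives a chain $M_0\leq M_1\leq\cdots$ in $\K$, with union $M$, having the two properties below. Here a finite subcomplex is called closed in $M$ if it is closed in some $M_i$.
\begin{enumerate}
\item[(M1)] Every member of $\K$ is isomorphic to a closed subcomplex of $M$.
\item[(M2)] Every isomorphism between finite closed subcomplexes of $M$ extends to an automorphism of $M$.
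\end{enumerate}
Let $\Gamma$ be the graph of $M$. Automorphisms of $M$ restrict to automorphisms of $\Gamma$.

\begin{prop}
The graph $\Gamma$ is $\omega$-categorical.
\end{prop}

\begin{proof}
By Proposition \ref{p:closure}, any $a$ vertices lie in a closed $P$ with $\delta(P)\leq ga$. By (K2), each cell $c$ of $P$ has $\rho_c\leq ga$. As $\delta(Q_k)\geq k$, the label of $c$ is at most $ga$. By (K1),
$$|P|\leq2^{ga}\max_{k\leq ga}|Q_k|.$$
Up to isomorphism, there are thus finitely many possibilities for $P$ with $a$ distinguished vertices. By (M2), $\Aut(M)$ has finitely many orbits on $a$-tuples of vertices, and hence so does $\Aut(\Gamma)$.
\end{proof}

The remaining proofs all rely on one observation. Let $B$ be closed in $M$, and let $Q_k$ be a block built from a system $(C,\Sy)$ of copies of $B$. By Proposition \ref{p:blockinK} and (M1), we may regard $Q_k$ as a closed subcomplex of $M$. Each $S\in\Sy$ is then closed in $M$, so \emph{every isomorphism from $B$ onto a member of $\Sy$ extends to an automorphism of $M$}.

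\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:prescribed}]
Part i) of Theorem \ref{thm:main} follows from Proposition \ref{p:girth}, (K2) and (M2). Every finite set of vertices lies in a finite closed $B$ containing an edge. Parts ii) and iii) follow from the observation, applied to the blocks of kinds (V) and (E) built for $B$ and the given number of colors. Taking for $F$ the two ends of an edge in ii) shows that the chromatic number is infinite. Finally, blocks of kind (H) have closed copies in $M$, whose graphs are induced in $\Gamma$ by Proposition \ref{p:girth}. This proves Theorem \ref{thm:prescribed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orders}]
Let $B$ be a finite closed subcomplex of $M$ containing an edge, with vertex set $F$. Let $\mu$ be an invariant measure on $\LO(\Gamma)\times[q]^\Gamma$, and let $\mu(p)$ be the probability of seeing the pattern $p$ on $F$. Take $r\geq q$ and consider the block of kind (O) built for $(B,r)$. Each $\varphi_e$ extends to an automorphism of $\Gamma$, so $\int f(x,p)\,d\mu(x)=\mu(p)$. By \eqref{e:pattern}, $|\mu(p)-\mu(\sigma p)|\leq1/r$. Since $r$ is arbitrary, the marginal of $\mu$ on $F$ is invariant under all permutations of $F$. The sets $F$ exhaust $\Gamma$, and i) follows.

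Taking $q=1$, we see that the uniform measure is the only invariant measure on $\LO(\Gamma)$. For minimality, let $x$ be any linear ordering of $\Gamma$, seen as a pattern with a constant coloring, and take $r>|F|!$. Some ordering $p$ of $F$ has $f(x,p)\geq1/|F|!$. By \eqref{e:pattern}, every ordering $p'$ of $F$ then has $f(x,p')>0$. So the orbit of $x$ meets every basic open set determined by $F$, and it is dense.
\end{proof}

\section{The scope of the construction}\label{s:scope}

Theorem \ref{thm:main} shows that the obstruction of Theorem \ref{thm:EHN} need not be present in an $\omega$-categorical graph of large girth with infinite degrees. It does not show that such a graph can have an $\omega$-categorical Ramsey expansion, and we leave this question open. Such an expansion must control colorings of all finite configurations, whereas we only treat vertices and edges. Obstructions unrelated to sparsity are also known, see \cite{BHJN} and \cite{BHK}.

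The limitation comes from the finite input rather than from the amalgamation. Theorem \ref{thm:class} allows forests glued along arbitrary closed subcomplexes, while Section \ref{s:limit} only glues along vertices and edges. Any further property that can be witnessed by $n$-local systems for every $n$ can be built into $\Gamma$ by adding it to the list (V), (E), (O), (H). In particular, this would apply to an analogue of Theorem \ref{thm:RR} for colorings of larger ordered closed subcomplexes.

\begin{thebibliography}{BHJN26}

\bibitem[AKL14]{AKL}
O.~Angel, A.~S. Kechris, and R.~Lyons, \emph{Random orderings and unique ergodicity of automorphism groups}, J. Eur. Math. Soc. \textbf{16} (2014), 2059--2095.

\bibitem[BHK26]{BHK}
M.~Bodirsky, J.~Hubi\v cka, and M.~Kone\v cn\'y, \emph{A counterexample to the Ramsey expansion conjecture}, preprint, arXiv:2612.28215, 2026.

\bibitem[BJM24]{BJM}
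S.~Braunfeld, C.~Jahel, and P.~Marimon, \emph{When invariance implies exchangeability (and applications to invariant Keisler measures)}, preprint, 2024.

\bibitem[BHJN26]{BHJN}
S.~Brenner, J.~Hubi\v cka, C.~Jahel, and J.~Ne\v set\v ril, \emph{Parity obstructions to precompact Ramsey expansions}, preprint, arXiv:2611.38698, 2026.

\bibitem[CSS99]{CSS}
G.~Cherlin, S.~Shelah, and N.~Shi, \emph{Universal graphs with forbidden subgraphs and algebraic closure}, Adv. in Appl. Math. \textbf{22} (1999), 454--491.

\bibitem[Erd59]{Er}
P.~Erd\H os, \emph{Graph theory and probability}, Canad. J. Math. \textbf{11} (1959), 34--38.

\bibitem[EH66]{EH}
P.~Erd\H os and A.~Hajnal, \emph{On chromatic number of graphs and set-systems}, Acta Math. Acad. Sci. Hungar. \textbf{17} (1966), 61--99.

\bibitem[Eva02]{Ev}
D.~M. Evans, \emph{$\aleph_0$-categorical structures with a predimension}, Ann. Pure Appl. Logic \textbf{116} (2002), 157--186.

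\bibitem[EHN19]{EHN}
D.~M. Evans, J.~Hubi\v cka, and J.~Ne\v set\v ril, \emph{Automorphism groups and Ramsey properties of sparse graphs}, Proc. Lond. Math. Soc. \textbf{119} (2019), 515--546.

\bibitem[Hen71]{He}
C.~W. Henson, \emph{A family of countable homogeneous graphs}, Pacific J. Math. \textbf{38} (1971), 69--83.

\bibitem[Hru88]{Hr}
E.~Hrushovski, \emph{A stable $\aleph_0$-categorical pseudoplane}, manuscript, 1988.

\bibitem[JT22]{JT}
C.~Jahel and T.~Tsankov, \emph{Invariant measures on products and on the space of linear orders}, J. \'Ec. polytech. Math. \textbf{9} (2022), 155--176.

\bibitem[KPT05]{KPT}
A.~S. Kechris, V.~G. Pestov, and S.~Todorcevic, \emph{Fra\"iss\'e limits, Ramsey theory, and topological dynamics of automorphism groups}, Geom. Funct. Anal. \textbf{15} (2005), 106--189.

\bibitem[NR78]{NR}
J.~Ne\v set\v ril and V.~R\"odl, \emph{On a probabilistic graph-theoretical method}, Proc. Amer. Math. Soc. \textbf{72} (1978), 417--421.

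\bibitem[RR23]{RR}
C.~Reiher and V.~R\"odl, \emph{The girth Ramsey theorem}, arXiv:2308.15589, 2023.

\end{thebibliography}

\end{document}
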